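# Liouville fillings of a flexibly fillable contact manifold have the same homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be the contact boundary of a flexible Weinstein domain $W_0$ of dimension $2n\ge6$. We prove that every Liouville filling of $Y$ has vanishing symplectic cohomology and the integral homology of $W_0$. No assumption is made on Chern classes, fundamental groups, intersection forms or the parity of $n$. We deduce that every almost Weinstein fillable almost contact class in dimension at least five contains infinitely many contact structures. We also obtain uniqueness of fillings up to diffeomorphism for a class of contact five-manifolds.

## 1. Introduction

Throughout, $n\ge3$ and $(Y,\xi)$ is a closed connected contact manifold of dimension $2n-1$.

By the Eliashberg–Floer–McDuff theorem [Mc], every Liouville filling of the standard sphere is diffeomorphic to a ball. Extensions to boundaries of subcritical and split domains are due to Oancea–Viterbo [OV], Barth–Geiges–Zehmisch [BGZ] and Zhou [Z3]. It is conjectured that the Liouville filling $W$ is also unique whenever $Y$ bounds a flexible Weinstein domain $W_0$; see [Z1, §1]. Even the homological form of this conjecture has been open. The best previous results known to me are the following.

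* Lazarev [La] proved that if $c_1(\xi)=0$, all *flexible* fillings have the same cohomology. He treated all Liouville fillings when $W_0$ embeds formally in a subcritical domain, which forces its intersection form to vanish.
* Zhou [Z1, Z2] determined the cohomology and intersection form of $W$, *assuming that $c_1(W)$ is torsion*.
* For arbitrary $W$, but still assuming that $c_1(\xi)$ is torsion, Zhou [Z2] determined the cohomology when $W_0$ has zero intersection form. For even $n$ he proved $SH^*(W)=0$ and bounded the total Betti number by that of $W_0$. For even $n$ with $b_1(W_0)=0$ he proved equality in this bound, and he determined the cohomology if in addition the intersection form has rank one.

We remove all of these hypotheses.

**Theorem A.** *Let $W_0$ be a flexible Weinstein domain of dimension $2n\ge 6$, and let $W$ be any Liouville filling of $Y=\partial W_0$. Then:*

1. *$SH^*(W;\mathbb Z)=0$.*
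2. *$H_j(W;\mathbb Z)\cong H_j(W_0;\mathbb Z)$ for every $j$. For $j<n$, the maps $H_j(Y)\to H_j(W)$ and $H_j(Y)\to H_j(W_0)$ are onto and have the same kernel.*
3. *If $Y$ is simply connected, so is $W$.*

**Corollary B.** *Every almost contact manifold of dimension at least five with an almost Weinstein filling carries infinitely many pairwise non-contactomorphic contact structures in its almost contact class.*

Lazarev [La] proved this when $c_1=0$.

**Corollary C.** *If $\dim W_0=6$, $\pi_1(W_0)=1$ and $H_2(W_0)$ is torsion-free, then every Liouville filling of $\partial W_0$ is diffeomorphic to $W_0$.*

**Corollary D.** *In Theorem A, if $c_1(\xi)$ is torsion, then $W$ and $W_0$ have isomorphic integral intersection forms.*

We do not prove symplectic uniqueness, nor smooth uniqueness in general.

**Method.** One step of our proof parallels the degree method of Geiges and Zehmisch [GZ]. They glue an unknown manifold into a cylinder and show that, unless there are short Reeb orbits, holomorphic discs sweep it out with degree one. The degree is computed where the geometry is standard, and degree one forces the discs to carry all homology and all of $\pi_1$.

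Proposition 4.2 is a Floer-theoretic analogue of this argument. Our cylinder has flexible handles attached, so short orbits are unavoidable. We arrange that breaking along them strictly raises a degree, and correct for it one degree at a time. Filtering by a boundary grading is an idea of Zhou [Z2], who also applies Rabinowitz Floer homology to other filling problems in [Z4].

Two further ingredients are needed. We construct contact forms for which the relevant curves cannot detect $c_1(\xi)$ (§§2–3). We then use Seidel's Cartan formula to recover the true grading of $H^*(W)$ (§5).

## 2. Contact forms

Let $f$ be a map from a symplectic manifold to $\mathbb{CP}^n$ such that $f^*\mathcal O(1)$ is the determinant of the tangent bundle. A loop whose $f$-image lies in a small ball inherits a trivialisation of the determinant from that ball. We call this its *small trivialisation*.

We write $r$ for the radial coordinate of a completion and $\mathbb D_a$ for the disc of area $a$.

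**Proposition 2.1.** *Let $W_0$ be flexible and simply connected. There is $\beta>0$ with the following property. For every $T>0$ and every sufficiently small $\varepsilon>0$ there are*

* *a Liouville domain $(X,\lambda)$ deformation equivalent to $W_0$,*
* *a compatible almost complex structure $J$ on $\widehat X$, cylindrical for $r\ge1$,*
* *a map $f:\widehat X\to\mathbb{CP}^n$, independent of $r$ for $r\geq 1$, with $f^*\mathcal O(1)\cong\det T\widehat X$,*

*such that:*

(a) *The unit vanishes in $SH^{<\beta}(X;\mathbb Z)$.*

(b) *$|df|\le\varepsilon$ for the metric equal to $d\lambda(\cdot,J\cdot)$ on $X$ and to $r^{-1}d\lambda(\cdot,J\cdot)$ for $r\ge1$.*

(c) *Every closed Reeb orbit $\gamma$ of period at most $T$ is nondegenerate, and $\mu_{CZ}(\gamma)+n-3\ge1$ in the small trivialisation.*

It is essential that $\beta$ does not depend on $T$ or $\varepsilon$.

### 2.1. Results used

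A *standard neighbourhood* of a Legendrian link $\Lambda$ is a set
$$U_\delta=\{|p|<\delta,\ |b|<\delta\}\subset(J^1\Lambda,db-p\,dq)$$
such that $U_{3\delta}$ embeds preserving the contact form. Put $m_\vartheta(q,p,b)=(q,\vartheta p,\vartheta b)$. A *loose satellite* of $\Lambda$ in $U_\delta$ is a link that is loose in $U_\delta$ and formally Legendrian isotopic to $\Lambda$ there.

**(F1)** [Mu, CE] In dimension at least five, every formal Legendrian link has a loose representative, unique up to Legendrian isotopy. Flexible Weinstein structures exist and are unique up to homotopy in each formal class, and may be based on any handle decomposition with indices at most $n$. A subcritical domain is deformation equivalent to $V\times\mathbb D_1$ with $V$ Weinstein.

**(F2)** [EMu] A codimension-zero formal symplectic embedding of a flexible domain of dimension at least six into a Liouville manifold is isotopic, after scaling the domain, to an exact symplectic embedding.

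**(F3)** [BEE, MS] Flexible domains have vanishing symplectic cohomology.

**(F4)** [La, proof of the main geometric lemma] Suppose the Reeb chords of $\Lambda$ of length at most $T+1$ are generic. Then there is a loose satellite $\Lambda^z$ such that, for all small $\vartheta$, the chords of $m_\vartheta\Lambda^z$ of length at most $T$ are nondegenerate and have degree at least $1$.

We recall the construction, because its locality matters. Surround an endpoint of each chord by a small hypersurface of Euler characteristic zero, and insert an even number of spun zig-zags along it. This shifts the Maslov potential at the endpoint as much as desired and preserves the formal class. The new chords are short and have degree at least $1$. Thus the construction applies to links, and it needs a trivialisation of $\det\xi$ only near the link and its chords.

**(F5)** [BEE, Ek; see also La] Attach sufficiently thin critical handles along a generic link of Legendrian spheres. The new closed orbits of period at most $T$ are nondegenerate and correspond to cyclic words $a_1\cdots a_k$ of chords. They run close to these chords and through the handles, and they have $\mu_{CZ}=\sum|a_i|$. This index computation is also local along the orbit.

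### 2.2. Two lemmas

The *stretch* of a contactomorphism $\Psi$ is $\max\Psi^*\alpha/\alpha$. The first lemma is a version of Lazarev's scaling argument.

**Lemma 2.2.** *Let $\Lambda',\Lambda''$ be loose satellites of $\Lambda$ in $U_\delta$. For all small $\vartheta$, there is a contact isotopy supported in $U_{3\delta}$ whose time-one map has stretch at most $e^2$ and takes $\Lambda'$ to $m_\vartheta\Lambda''$.*

*Proof.* By (F1), a compactly supported contact isotopy of $U_\delta$ ends in a map $\psi$ with $\psi(\Lambda')=\Lambda''$.

Choose $k:\mathbb R\to\mathbb R$ with $0<k'\le3$, with $k(b)=\vartheta b$ for $|b|\le\delta$, and with $k(b)=b$ for $|b|\ge2\delta$. Put $k_t=(1-t)\,\mathrm{id}+tk$. The contact isotopy $(q,k_t'(b)p,k_t(b))$ has a Hamiltonian $h_t(b)$ satisfying
$$h_t'\circ k_t=(k'-1)/k_t'\le2.$$

Multiply $h_t$ by a cut-off function of $|p|$ that equals $1$ for $|p|\le\delta$ and $0$ for $|p|\geq2\delta$. The Reeb derivative of the product is still at most $2$. Hence its time-one map $S$ has stretch at most $e^2$, and $S=m_\vartheta$ on $U_\delta$. For small $\vartheta$, the map $S\psi$ is as required. ∎

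The second lemma uses Gromov's twisting construction; compare [EMi, Ch. 12].

**Lemma 2.3.** *Let $V=\{\rho\le1\}$ be a Liouville domain with radial coordinate $\rho$. Let $P\subset\operatorname{Int}V$ be compact and let $\kappa>1$. For small $\eta$, the set $\{\rho\le2\kappa\}\times\mathbb D_\eta$ embeds symplectically in any given neighbourhood of $V\times\{0\}\subset\widehat V\times\mathbb C$. The embedding is the inclusion on $P\times\mathbb D_\eta$ and maps no other point to $P\times\mathbb C$.*

*Proof.* Choose a slightly smaller copy $V'$ of $V$ containing $P$ in its interior. A radial diffeomorphism identifies $\{\rho\le2\kappa\}$ with $(V,\lambda_1)$, where $\lambda_1=\lambda_V$ near $V'$. The segment from $d\lambda_V$ to $d\lambda_1$ consists of symplectic forms.

Write $\lambda_1-\lambda_V$ as a finite sum $\sum p_i\,dq_i$, with all functions vanishing near $V'$. For large $l$, pass from $\lambda_V$ to $\lambda_1$ by adding the terms $p_i\,dq_i/l$ one at a time, in cyclic order. Every intermediate form has symplectic differential.

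Consider one step, from $\lambda'$ to $\lambda''=\lambda'+p\,dq$. Given $\eta'>0$, choose an area-preserving immersion $j$ of a rectangle containing the image of $(p,q)$ into $\operatorname{Int}\mathbb D_{\eta'}$, with $j(0)=0$. The graph of $j\circ(p,q)$ is a symplectic embedding of $(V,d\lambda'')$ in $(V,d\lambda')\times\mathbb D_{\eta'}$.

Its normal bundle is trivial relative to $V'$, because $V$ retracts onto $V'$. So the embedding extends to $V\times\mathbb D_{\eta''}$ for small $\eta''$, as the inclusion over $V'$. Compose these embeddings, working throughout with germs near $V$. Each is close to a graph, which gives the last assertion. ∎

### 2.3. Proof of Proposition 2.1

**Step 1: placing the attaching link.** By (F1), $W_0$ is $V\times\mathbb D_1$ with critical handles attached along a loose link. We arrange that the link is smoothly isotopic into $\operatorname{Int}P\times S^1$, where $P\subset \operatorname{Int}V$ is a Liouville subdomain with $c_1(P)=0$.

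Suppose $n\ge4$. By general position the link misses the skeleton of one page $V\times\{1\}$, so it can be isotoped into $\operatorname{Int}V\times S^1$. Its generic projection to $V$ is an immersion with transverse double points. Let $P$ be a regular neighbourhood of the image, made connected by adding $1$-handles.

Then $H^2(P)=0$, and $P$ has handles of index at most $n-1=\frac12\dim P$. Give $P$ a flexible structure in the formal class induced from $V$, and apply (F2). After enlarging $V$ and changing $\lambda_V$ by a compactly supported exact form, $P$ is a Liouville subdomain.

Suppose $n=3$. By [Sm] and (F1), we may use only a $0$-handle, $2$-handles and $3$-handles. Slide the $2$-handles so that $c_1$ vanishes on all but at most one of them. Build $V$ from the corresponding $2$-handles, and let $P$ contain those on which $c_1$ vanishes. The attaching $2$-spheres lie in $\ker c_1=\pi_2(P)$, so they are homotopic into $P\times S^1$. Now use the following observation.

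> **(∗)** A link of $2$-spheres in a simply connected $5$-manifold that is homotopic into a connected open set is isotopic into it.

Indeed, a generic homotopy is an isotopy except at finitely many crossing changes. Each of these is a finger move along an arc. Starting from the link in the open set, each successive arc can be isotoped into that set, because link complements are simply connected.

**Step 2: the subcritical part.** Choose a Morse function $g\geq0$ on $\widehat V$ with indices at most $n-1$ and with $g=\rho$ for $\rho\ge1$. Let $G_0$ equal $1$ on $V$ and be a concave function of $\rho$ for $\rho\geq1$, vanishing at $\rho=2$. Put $G=G_0-\tau g$.

Let $Z_V$ be the Liouville field of $V$, with flow $\phi^t$. Fix $\tau>0$ so small that $G\ge\frac12$ on $V$ and $G-Z_VG\ge\frac12$ on $\{G\ge0\}$. Set
$$B=\{(v,z):\pi|z|^2\le G(v)\},\qquad B_{\kappa,\eta}=(B,\ \kappa\lambda_V+\eta\lambda_{\mathbb C}).$$
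The Liouville field $Z$ and the radial function $r$ of $B_{\kappa,\eta}$ do not depend on $\kappa$ or $\eta$. Let $O\subset\partial B$ be the part lying over $\operatorname{Int}P$.

Choose $f_V:\widehat V\to\mathbb{CP}^n$ classifying $\det T\widehat V$ and constant on $P$. Put
$$f(v,z)=f_V(\phi^{\chi(r)}v),$$
where $\chi=0$ near $r=0$ and $\chi=-\log r$ for $r\ge\frac12$. This map is $Z$-invariant near $\partial B$ and constant near $O$.

Both $f$ and $r$ are invariant under rotation of $z$, so the $\mathbb C$-factor contributes nothing to their Poisson brackets. Embed $\mathbb{CP}^n$ in Euclidean space and write $f_i$ for the components of $f$. Then
$$\{f_i,f_j\}=O(1/\kappa),\qquad df(\text{Reeb})=\pm\{r,f\}=O(1/\kappa),\tag{1}$$
uniformly in $\eta$.

A Reeb trajectory of length at most $T$ is a trajectory of the Hamiltonian $\pi|z|^2-G$ of duration at most $2T$. Its $V$-component follows the fixed Hamiltonian flow of $-G$ for time at most $2T/\kappa$. Nonconstant periodic orbits of that flow in $\{G\geq0\}$ have periods bounded away from zero.

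For large $\kappa$, the closed orbits of period at most $T$ are therefore covers of the circles over critical points of $g$. They are nondegenerate. The $k$-fold circle over a critical point of index $j$ has
$$\mu_{CZ}=2k+n-1-j\ge2.\tag{2}$$
Fix $\kappa$ large in terms of $T$ and $\varepsilon$.

**Step 3: embedding in a fixed domain.** By Step 1 and (F1), we may take $W_0$ to be $B_{1,1}$ with handles attached along a loose satellite $\Lambda$ of a Legendrian link $\Lambda^0$. We take the neighbourhood $U_{3\delta}$ of $\Lambda^0$ inside $O$. This model does not depend on $T$ or $\varepsilon$. By (F3), its unit vanishes in $SH^{<\beta_0}$ for some $\beta_0$.

Let $L$ be the union of the cores of the handles and the backward Liouville cone of $\Lambda$. Since $P$ is a Liouville subdomain, $L\cap B\subset P\times\mathbb C$.

The map $(v,z)\mapsto(\phi^{\log\kappa}v,\sqrt\eta z)$ identifies $B_{\kappa,\eta}$ with a star-shaped subdomain of $\{\rho\le2\kappa\}\times\mathbb D_\eta$. Following Liouville trajectories gives a contactomorphism $\theta:\partial B_{1,1}\to\partial B_{\kappa,\eta}$. For small $\eta$ it maps $O$ into $O$. Its conformal factor on $O$ lies in $[\eta/2,2\eta]$, as one sees by comparing the values of $|z|^2$.

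Fix $\eta$ so small that Lemma 2.3 embeds $B_{\kappa,\eta}$ in $W_0$. The part of $L$ outside the image consists of Lagrangian discs attached along $\theta(\Lambda)$.

**Step 4: making chords positive.** Choose a small contact perturbation $\sigma$, of stretch at most $2$, such that $\Lambda^1=\sigma\theta(\Lambda^0)$ is generic. Choose a standard neighbourhood $U^1$ of $\Lambda^1$ inside $O$.

By (1), $f$ maps $U^1$ and all chords of $\Lambda^1$ of length at most $T+1$ into one small ball. Use this ball to grade chords, and take $\Lambda^z\subset U^1$ from (F4). Now apply three contactomorphisms.

* Lemma 2.2, conjugated by $\theta$, takes $\theta(\Lambda)$ to $\theta(m_\vartheta\Lambda)$ with stretch at most $4e^2$.
* For small $\vartheta$, the map $\sigma$ takes this to a loose satellite of $\Lambda^1$ in $U^1$.
* Lemma 2.2 takes the result to $\Lambda'=m_{\vartheta'}\Lambda^z$, for small $\vartheta'$.

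The composite $\Psi$ is contact isotopic to the identity and satisfies $\Psi^*\alpha=h\alpha$ with $h\le8e^4<500$.

Let $X$ be $B_{\kappa,\eta}$ with thin handles attached along $\Lambda'$. It is deformation equivalent to $W_0$. Extend $f$ by a constant over the handles. It still classifies the determinant, since the attaching spheres are simply connected. Property (c) follows from (2), (F4) and (F5).

The Hamiltonian lift of $\Psi$, cut off near the skeleton, identifies $\{r\le h/500\}\subset B_{\kappa,\eta}$ with $B_{\kappa,\eta}$ scaled by $1/500$. It takes the trace of $L$ on the boundary to $\Lambda'$. By the neighbourhood theorem for the attached Lagrangian discs, $(X,\lambda/500)$ embeds symplectically in $W_0$ once the handles are thin enough. The embedding is exact because $X$ is simply connected. Filtered Viterbo transfer gives (a) with $\beta=500\beta_0+1$.

**Step 5: the almost complex structure.** The estimates (1) persist on $X$, since $f$ is constant on the modified region. Consider the metric $\kappa|df(\cdot)|^2+s\,g_0$, where $g_0$ is any metric and $s>0$ is small.

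By (1), its symplectic eigenvalues are bounded by a constant $C$ independent of $\kappa$ and $\eta$. Polar decomposition therefore gives a compatible $J$ with
$$d\lambda(w,Jw)\ge(\kappa/C)\,|df(w)|^2.$$

Apply the same construction to $\xi$ on $\partial X$, and extend it by $JZ=\text{Reeb}$. Since $df(Z)=0$, (1) gives $|df|^2=O(1/\kappa)$ for this cylindrical structure as well.

Interpolate in a collar along geodesics in the space of compatible complex structures. Squared norms of covectors are convex along these geodesics, so the estimate persists. This proves (b). ∎

## 3. Floer complexes and their leading terms

In §§3–5, $W_0$ is simply connected. Take $T=c(n)\beta$, where the constant $c(n)$ is specified at the start of §4. Take $\varepsilon$ as in Lemma 3.1 below. Apply Proposition 2.1 with period bound $10T$, and let $\alpha$ be the resulting contact form on $Y=\partial X$.

Let $W$ be any Liouville filling of $Y$, normalised to induce $\alpha$. Coefficients are $\mathbb Z$, $\mathbb Z/m$ or $\mathbb Q$.

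### 3.1. Set-up

We use the standard constructions of [CFO, CO]. For $M\in\{X,W\}$ and small $\nu>0$, put
$$M_\nu=(M,\nu\lambda)\cup([\nu,\infty)\times Y,\ r\alpha).$$
Use a fixed almost complex structure on $M$, namely $J$ when $M=X$, and use the cylindrical $J$ on the end. Letting $\nu\to0$ stretches the neck. Generic small perturbations of $J$ are made in $r\ge\frac12$ and are the same for both fillings.

Fix $S\in(4T,5T)$ that is not a period. We use two Hamiltonians.

* $H$ vanishes for $r\le1$, is convex in $r$, and quickly attains slope $S$.
* $H^\vee\ge H$ is a constant greater than $2T$ for $r\le\frac12$. It has slope $-S$ on most of $[\frac12,1]$ and a minimum at $r=1$. It agrees with $H$ from just before the first nonconstant orbit of $H$ onwards.

Make the usual small perturbations near nonconstant orbits and near the minimum of $H^\vee$. After $\nu$ has been fixed, perturb $H$ on $r\le1$ by a sufficiently small Morse function with one minimum. For equations involving only $H$, keep all data autonomous and independent of parameters on $r\le1$.

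The *level* of an orbit $x$ is $\int x^*\lambda-\int H\,dt$, with $H^\vee$ in place of $H$ where appropriate. Differentials lower the level. Its *degree* is $|x|=n-\mu_{CZ}(x)$ in the small trivialisation, normalised so that constant orbits have their Morse index. Let $F^k$ be the span of generators of degree at least $k$, and let $y_k$ be the degree $k$ part of a chain $y$.

Let $(C,d)$ be the quotient complex generated by the nonconstant orbits of $H$ of level below $T$. It has a connecting homomorphism
$$\delta:H(C)\to H^*(M).$$

For $-T\le a<b\le T$, let $(R^{(a,b)},D)$ be the complex of $H^\vee$ in that range of levels. It computes filtered Rabinowitz Floer homology. By Proposition 2.1(c), its generators are:

* positively traversed Reeb orbits, of positive level and degree at most $2n-4$;
* critical points on $Y$, of level approximately $0$ and degree in $[0,2n-1]$;
* negatively traversed Reeb orbits, of negative level and degree at least $3$.

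We have $H(R^{(0-,0+)})=H^*(Y)$. The continuation map $\Phi:C\to R^{(0+,T)}$ is the identity plus terms lowering the level, so it is an isomorphism. It identifies $\operatorname{res}\circ\,\delta$ with the connecting map of $R^{(0-,T)}$, where $\operatorname{res}:H^*(M)\to H^*(Y)$ is restriction.

We also need three operators from [Se]. Choose a generic section of $\det TM_\nu$. On the end it should be $r$-invariant and the same for both fillings. Along orbits it should be nonzero and induce the small trivialisation. Let $\Gamma$ be its zero set, so that $u\cdot\Gamma$ is the relative Chern number $c_1(u)$ of a cylinder $u$. The operators are:

* the BV operator $\Delta$, defined by a one-parameter family of Floer equations;
* the cap product $\iota$, defined by requiring a fixed marked point to map to $\Gamma$;
* the Cartan homotopy $\Xi$, defined by a two-parameter family with one such incidence condition.

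Assign to $d,D,\Phi,\Delta,\iota,\Xi$ the *nominal degrees* $m=1,1,0,-1,2,0$ respectively. The corresponding moduli space with input $x$ and output $y$ has dimension
$$|y|-|x|-m+2c_1(u).\tag{3}$$

### 3.2. Curves do not detect the Chern class

**Lemma 3.1.** *Suppose $\varepsilon$ is small in terms of $T$ and $n$. Let $u$ solve one of the above equations, with energy at most $3T$ and with ends of level in $(-T,T)$. Suppose that $u$ is either a cylinder in $X_\nu$, or a cylinder with negative punctures in $(0,\infty)\times Y$. Then $c_1(u)=0$.*

*Proof.* First omit the Morse perturbation of $H$. Use the metric of Proposition 2.1(b). In this proof, "bounded" means bounded in terms of $T$ and $n$ alone.

On $r\le\frac12$ the curve is holomorphic. By Stokes' theorem,
$$A(\varrho)=\int_{r\circ u=\varrho}u^*\alpha$$
is nonnegative, nondecreasing in $\varrho$, and at most $6T$. In particular, the punctures have period at most $6T$.

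The cylindrical area form on $u$ is $d\log r\wedge\alpha+d\alpha$. Hence the part of $u$ over any unit interval of $\log r$ in this region has area at most $12T$. By the coarea formula, each such interval contains a regular level of bounded length. If $u$ lies in $X_\nu$, its part in $X$ has area $A(\nu)\le6T$.

Choose one of these levels, $r=\varrho_0\in[\frac1{2e},\frac12]$. Over $r\ge\varrho_0$, the integral of $|\partial_su|^2$ is bounded and the Hamiltonian vector field has bounded norm. By the Floer equation, the part of this region over a unit interval of $s$ has bounded Dirichlet energy. So each such interval contains a slice $s=\text{const}$ whose part in this region has bounded length.

Exhaust the domain by compact regions $\emptyset=\Omega_0\subset\Omega_1\subset\cdots$ as follows. First add successive $s$-slabs of $\{r\ge\varrho_0\}$ until the whole level $r=\varrho_0$ is included. Then also add successive $r$-slabs below $\varrho_0$, and finally the part in $X$ if there is one. Every $\partial\Omega_k$ has bounded total length, and every $\Omega_{k+1}\setminus\Omega_k$ has bounded area.

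Thus $f\circ u(\partial\Omega_k)$ has length $O(\varepsilon)$. Cone off its components inside small balls, using total area $O(\varepsilon^2)$. This closes $f\circ u(\Omega_k)$ to a cycle of some degree $n_k\in\mathbb Z=H_2(\mathbb{CP}^n)$.

Integrating the Fubini–Study form gives $|n_{k+1}-n_k|=O(\varepsilon^2)<1$. Hence every $n_k$ is zero. For large $k$, $n_k=c_1(u)$.

With a sufficiently small Morse perturbation, the conclusion follows by compactness. The additional parts of a trajectory running to a critical point consist of short loops and contribute no Chern number. ∎

By (3), all six operators for $X$ are homogeneous of their nominal degree. We denote them by $d_0,D_0,\Phi_0$, and so on. The connecting map $\delta_0$ for $X$ is homogeneous of degree one.

**Lemma 3.2.** *For generic data and small $\nu$, each operator $\mathcal P\in\{d,D,\Phi,\Delta,\iota,\Xi\}$ for $W$, on $C$ or $R$ as appropriate, has the form*
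$$\mathcal P=\mathcal P_0+(\text{terms of degree greater than }m).$$
*Moreover, every Floer trajectory between generators of $C$, of any index, has output degree at least its input degree. It contains a path in $\{r>\nu\}$ from input to output.*

*Proof.* Take solutions in $M_\nu$ with fixed input $x$ and output $y$, and let $\nu\to0$. Apply neck-stretching compactness [BEHWZ], in the form used in [BO] and [CO, §9.5].

The cylinder cannot degenerate along an essential circle in the neck or in the region where the Hamiltonian is constant. Such a circle would have limiting level at most $0$ for the operators defined on $C$, and less than $-T$ for $D$. This is less than the level of $y$, contradicting nonnegativity of energy.

Exactness excludes closed bubbles, and also holomorphic components with only negative ends. So the top level is a possibly broken Floer cylinder from $x$ to $y$, with negative punctures at orbits $\gamma_i$ of period at most $6T$.

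Every nontrivial piece meets the region where the data are generic, so it is regular. By Lemma 3.1, the dimensions of the pieces add up to at most
$$|y|-|x|-m-\sum_i\bigl(\mu_{CZ}(\gamma_i)+n-3\bigr).$$
This bound also holds if a marked point falls into a puncture. In that case the incidence condition is replaced by a condition on the position of the puncture, which again has codimension two. No regularity of the lower levels is needed.

By Proposition 2.1(c), $|y|-|x|\ge m$, with strict inequality if there is a puncture. So for small $\nu$, all solutions with $|y|-|x|=m$ lie in the common end of $W_\nu$ and $X_\nu$, and their counts agree.

The argument used no bound on the index. Together with connectedness of the top level, it therefore gives the last two assertions. All conclusions persist under a sufficiently small Morse perturbation of $H$. ∎

In particular $\Phi$ preserves the filtration $F$. So does $\Phi^{-1}$, which is a finite geometric series in $\mathrm{id}-\Phi$.

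Finally, filtered symplectic and Rabinowitz Floer homology are modules over filtered symplectic cohomology, and the unit acts by the canonical maps [CO, §10]. Proposition 2.1(a) therefore gives the following two facts. We enlarge $\beta$ slightly, in advance, to absorb the perturbations.

**(X1)** Every class in $H^j(X)$ is $\delta_0$ of a $d_0$-cocycle of degree $j-1$ and level below $\beta$. A $d_0$-cocycle of level below $b$ that is killed by $\delta_0$ has a primitive of level below $b+\beta$.

**(X2)** The map $H(R^{(a,b)},D_0)\to H(R^{(a+\beta,b+\beta)},D_0)$ is zero.

## 4. Degree one

Call a chain *low* if its level is at most $\beta$ times a constant depending only on $n$. Each construction in §§4–5 uses (X1) and (X2) a number of times bounded in terms of $n$. The number of constructions performed in succession is bounded in the same way. We choose $c(n)>2n+2$ larger than all the resulting constants, so that every chain below has level less than $T$.

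**Lemma 4.1.** *Let $k\in\{-1,0\}$, and let $z\in F^kR^{(-T,b)}$ be a $D$-cocycle, with $b>0$ low. Its image in $R^{(0-,\,b+(2n+1)\beta)}$ is $Dp$ for some $p\in F^{k-1}$.*

*Proof.* The leading term $z_k$ is $D_0$-closed. After shifting the range of levels up by $\beta$, (X2) gives $z_k=D_0p_{k-1}$. Then $z-Dp_{k-1}\in F^{k+1}$.

Repeat until the remainder lies in $F^{2n}$. It then involves only negatively traversed orbits, which vanish in the stated quotient. ∎

The $H^0$-component of $\delta(x)$ is the degree of the evaluation map on the Floer planes asymptotic to $x$. The next proposition produces planes of degree one and draws the consequences as in [GZ, §6].

**Proposition 4.2.**

1. *There is a low integral cocycle $x\in F^{-1}C$ with $\operatorname{res}\delta(x)=1$.*
2. *$SH^*(W;\mathbb Z)=0$. Every class in $H^*(W)$ is $\delta(y)$ for a low cocycle $y\in F^{-1}C$.*
3. *$W$ is simply connected.*
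4. *If $y\in F^{-1}C$ is a low cocycle with $\delta(y)=0$, then $y=dp$ for a low $p\in F^{-2}C$.*

*Proof.* (1) The image of $1\in H^0(W)$ in $H(R^{(-T,0+)})$ is represented by a cocycle in $F^0$ that projects to $1\in H^0(Y)$. Apply Lemma 4.1. The positive-level part $p_+$ of the primitive is a cocycle whose image under the connecting map is $1$. Take $x=\Phi^{-1}p_+$.

(2) The class $\delta(x)$ is $1$ plus terms of positive degree, so it is invertible. It maps to zero under the unital ring map $H^*(W)\to SH^*(W)$. Hence $SH^*(W)=0$.

The cap action of $H^*(W)$ on $C$ counts Floer trajectories with an incidence condition. It does not raise the level, and it preserves $F$ by Lemma 3.2. The map $\delta$ is linear for this action, up to sign. So the cocycles $w\cap x$, for $w\in H^*(W)$, map onto $H^*(W)\cdot\delta(x)=H^*(W)$.

(3) Since $Y$ is simply connected, the end lifts to the universal cover $\widetilde W$. Lift all generators of $C$ to one fixed lift of the end. By the path statement in Lemma 3.2, the lift $\tilde x$ is a cocycle modulo constant orbits in the lifted Floer complex.

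Its differential is then a finitely supported Morse cocycle on $\widetilde W$. The degree zero part of this cocycle takes the same integer value on every lift of the minimum. By (1), these values add up to $1$. Hence the cover has one sheet.

(4) The class of $y$ comes from $SH^{<b}(W)$ for some low $b$. By naturality of continuation, $\Phi y$ is the positive-level part of a cocycle in $R^{(-T,b)}$. All other generators have nonnegative degree, so this cocycle lies in $F^{-1}$. Apply Lemma 4.1 and take positive-level parts. ∎

For a low cocycle $y\in F^{j-1}C$ with $j\geq0$, define its *leading class*
$$\sigma_j(y)=\delta_0[y_{j-1}]\in H^j(X).$$

**Lemma 4.3.** *The following statements hold, with all chains low.*

(a) *$\operatorname{res}\delta(y)=\operatorname{res}\sigma_j(y)+(\text{terms of degree}>j)$.*

(b) *If $\sigma_j(y)=0$, then $y-dq\in F^j$ for some $q$ of degree $j-2$.*

(c) *A cocycle in $F^k$ with $k\ge n$ has a primitive in $F^{k-1}$.*

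(d) *$\sigma_{n-1}$ and $\sigma_n$ are onto.*

(e) *Let $j\le n$ and $w\in H^*(W)$. If $\operatorname{res}w$ has no component of degree less than $j$, then $w=\delta(y)$ for a cocycle $y\in F^{j-1}$.*

*Proof.* Part (a) follows from Lemma 3.2 for $D$ and $\Phi$. Part (b) follows from (X1).

For (c), iterate (b). This is possible because $H^j(X)=0$ for $j>n$, and it ends because $F^{2n}C=0$.

For (d), let $j\in\{n-1,n\}$. By (X1), represent the given class by a $d_0$-cocycle $y_0$ of degree $j-1$. Then $dy_0\in F^{j+1}$, so (c) gives $dy_0=dq$ with $q\in F^j$. Take $y=y_0-q$.

For (e), start from Proposition 4.2(2). The restriction $H^i(X)\to H^i(Y)$ is injective for $i<n$. So (a) shows successively that the leading class vanishes in each degree $i<j$, and (b) raises the filtration each time. ∎

Parts (a), (d) and (e) give the following.

**Corollary 4.4.** *For $j<n$, we have $\operatorname{res}H^j(W)\subset\operatorname{res}H^j(X)$, with equality for $j=n-1$.*

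## 5. No cohomology above the middle dimension

The map $\delta$ for $W$ is only known to respect parity, since planes in $W$ may have nonzero Chern number. We now recover the integer grading, first in a case where Chern classes account for all cohomology below degree $n$.

**Proposition 5.1.** *Suppose the map $W_0\to BU$ classifying the stable complex tangent bundle is $n$-connected. Then $H_j(W;\mathbb Z)\cong H_j(W_0;\mathbb Z)$ for all $j$.*

*Proof.* **Step 1: all leading classes occur.** Work over a field. Let $\mathcal C=H^{<n}(BU)$. For $c\in\mathcal C$, write $c(X)$ and $c(W)$ for the corresponding characteristic classes. They have the same restriction to $Y$. By hypothesis, $c\mapsto c(X)$ is an isomorphism onto $H^{<n}(X)$.

If $c$ has degree $j$, Lemma 4.3(e) and (a) give a low cocycle $y_c\in F^{j-1}$ with
$$\delta(y_c)=c(W),\qquad\sigma_j(y_c)=c(X).$$
Together with Lemma 4.3(d), this shows that every $\sigma_j$ is onto. We deduce:

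> **(S)** If $y\in F^k$, $k\ge-1$, is a low cocycle with $\delta(y)=0$, then $y$ has a low primitive in $F^{k-1}$.

To prove (S), start with a primitive $p\in F^{-2}$ from Proposition 4.2(4). Suppose $p\in F^i$ with $i<k-1$. Then $p_i$ is $d_0$-closed. Choose a cocycle $y'\in F^i$ with leading class $\delta_0[p_i]$, taking $y'=0$ if this class vanishes. By (X1), $p_i-y_i'=d_0q$ for some $q$ of degree $i-1$. Then $p-y'-dq\in F^{i+1}$ is again a primitive of $y$. Iterating proves (S).

**Step 2: there is no torsion.** Let $I\subset H^*(W)$ consist of the classes whose restriction to $Y$ has no component of degree less than $n$. By Corollary 4.4,
$$H^*(W)=\mathcal C(W)\oplus I.\tag{4}$$
By Lemma 4.3(a) and (e), $I$ consists of the classes $\delta(y)$ with $y\in F^{n-1}$ a low cocycle. Define
$$I\to H^n(X),\qquad\delta(y)\mapsto\sigma_n(y).\tag{5}$$
This map is well defined by (S), injective by Lemma 4.3(b) and (c), and onto by Lemma 4.3(d).

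Thus $W$ and $X$ have the same total Betti number over every field. The homology of $X$ is torsion-free: it agrees with that of $BU$ below degree $n$, and $X$ has no handles above index $n$. Hence the homology of $W$ is torsion-free too. From now on we work over $\mathbb Q$.

**Step 3: the Cartan formula.** This step applies to both fillings, on the full Floer complex of $H$ below level $T$. We have $d\Delta+\Delta d=0$ and $d\iota=\iota d$.

Let $d'$ count rigid trajectories $u$ with weight $u\cdot\Gamma$. Seidel's Cartan homotopy formula [Se] says that $\Xi$ is a chain homotopy between $d'$ and $\pm(\Delta\iota-\iota\Delta)$. All sums are finite here, so his formal variable may be set equal to $1$.

Let $N$ multiply each generator by its degree. By (3), $Nd-dN-d=-2d'$. Rescale $\iota$ by $\pm2$ and put $Q=N\pm2\Xi$. With the appropriate signs we obtain
$$Qd-dQ-d=\Delta\iota-\iota\Delta.\tag{6}$$

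All solutions between constant orbits are gradient lines. These cannot lower the Morse index, and those that preserve it are constant and miss $\Gamma$. So on the subcomplex of constant orbits, $\Delta=\Xi=0$, and $\iota$ induces cup product with a nonzero multiple of $c_1$.

Suppose $y\in C$ is a cocycle with $\iota y=dz$ and $\Delta y=dz'$ in $C$. Put
$$\mu=Qy-\Delta z-\iota z'.$$
We claim that $\mu$ is a cocycle of $C$ and that
$$\delta(\mu)\equiv(N-1)\,\delta(y)\pmod{c_1\cdot H^*(M)}.\tag{7}$$

In the full complex write $dy=w$, $\iota y=dz+e$ and $\Delta y=dz'+e'$, where $w,e,e'$ are combinations of constant orbits. Then $de'=-\Delta w=0$. By (6),
$$dQy=(N-1)w-\Delta dz+\iota dz'+\iota e'.$$
Hence $d\mu=(N-1)w+\iota e'$, which proves the claim.

**Step 4: comparing degrees.** If $y\in F^{n-2}$ is a low cocycle, then $\iota y\in F^n$ is exact, so $c_1\,\delta(y)=0$. Thus $c_1$ annihilates $I$, and it annihilates the classes $c(W)$ of degree $n-1$. By (4),
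$$c_1\cdot H^*(W)\subset H^{\le n}(W).\tag{8}$$

Let $w\in H^j(W)$ with $j>n$. Then $w\in I$, so $w=\delta(y)$ with $y\in F^{n-1}$.

By Lemma 4.3(c), $\iota y=dz$ with $z\in F^n$. Also $\Delta y\in F^{n-2}$, and $\delta(\Delta y)=0$ because $\Delta$ vanishes on constant orbits. So (S) gives $\Delta y=dz'$ with $z'\in F^{n-3}$.

By Lemma 3.2, the resulting cocycle $\mu$ lies in $F^{n-1}$, and its leading terms satisfy
$$\mu_{n-1}=Q_0y_{n-1}-\Delta_0z_n-\iota_0z'_{n-3},\qquad \iota_0y_{n-1}=d_0z_n,\qquad\Delta_0y_{n-1}=d_0z'_{n-3}.$$
Apply (7) to $X$. Since $\sigma_n(y)$ has degree $n$, we get
$$\sigma_n(\mu)-(n-1)\sigma_n(y)\in c_1\cdot H^{n-2}(X).$$

This class equals $\sigma_n(\iota y_c)$ for some $c\in\mathcal C$ of degree $n-2$. Injectivity of (5) now gives
$$\delta(\mu)\equiv(n-1)w\pmod{c_1\cdot H^*(W)}.$$
On the other hand, (7) for $W$ gives $\delta(\mu)\equiv(j-1)w$. By (8), $(j-n)w\in H^{\le n}(W)$, so $w=0$.

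Thus $H^{>n}(W)=0$. By Lefschetz duality, restriction to $Y$ is then injective below degree $n$, so $I=H^n(W)$. Now (4) and (5) show that $W$ and $X$ have the same Betti numbers in every degree. Both have torsion-free homology, so the proposition follows. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Part (3) is Proposition 4.2(3), because $\pi_1(W_0)=\pi_1(Y)$.

Now let $W_0$ be arbitrary. We attach handles of indices $k=2,\dots,n$ to make its map to $BU$ $n$-connected. This is surgery below the middle dimension, as in [BCS]. At stage $k$, each generator of the $k$-th relative homotopy group is represented by a $(k-1)$-sphere in the boundary with a stable complex trivialisation. Since $k\le n$, this determines formal isotropic attaching data. The $h$-principle [CE, Mu] realises these data, and we take the spheres loose when $k=n$.

Call the resulting flexible domain $W_0'$. Attach the same cobordism to $W$ to obtain a Liouville filling $W'$ of $\partial W_0'$. By Proposition 4.2, $SH^*(W';\mathbb Z)=0$. Viterbo transfer is unital, so (1) follows.

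By Proposition 5.1, $W'$ and $W_0'$ have the same homology. Handles of index at most $n$ do not change homology above degree $n$, with any coefficients. They also change both Euler characteristics by the same amount. Hence
$$H_j(W)=0\ \text{ for }j>n,\qquad H_n(W)\text{ is free},\qquad\chi(W)=\chi(W_0).$$
By duality, $H_j(W,Y)=0$ for $j<n$. So $H_j(Y)\to H_j(W)$ is an isomorphism for $j\le n-2$ and is onto for $j=n-1$. The same holds for $W_0$.

Next we show that the image of $H^{n-1}(W;\mathbb Z/m)$ in $H^{n-1}(Y;\mathbb Z/m)$ does not depend on $W$. Attach Weinstein $2$-handles along circles generating $\pi_1(Y)$, obtaining $W''$ and $W_0''$. By Corollary 4.4, the image of $H^{n-1}(W'')$ in $H^{n-1}(\partial W'')$ does not depend on $W$.

Let $Y^\circ\subset Y\cap\partial W''$ be the complement of the attaching regions. The map $H^{n-1}(W'')\to H^{n-1}(W)$ is onto, since $n\ne2$. The map $H^{n-1}(Y)\to H^{n-1}(Y^\circ)$ is injective, since the circles have codimension $2n-2>n-1$. So the image of $H^{n-1}(W)$ in $H^{n-1}(Y)$ is determined by the image of $H^{n-1}(W'')$ in $H^{n-1}(Y^\circ)$. This proves the claim.

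Homomorphisms to finite cyclic groups separate the elements of a finitely generated abelian group. The kernel of $H_{n-1}(Y)\to H_{n-1}(W)$ is therefore the common annihilator of these images, over all $m$. Hence it equals the kernel for $W_0$.

This proves (2) for $j\ne n$. The groups in degree $n$ are free, and they have equal rank because the Euler characteristics agree. ∎

### Proof of Corollary B

Let $A$ be an almost Weinstein filling. The standard almost contact sphere has infinitely many almost Weinstein fillings $M_i$ with pairwise different homology [La]. Give each boundary connected sum $A\natural M_i$ its flexible structure. The contact boundaries lie in the given almost contact class. By Theorem A they are pairwise non-contactomorphic. ∎

### Proof of Corollary C

By Theorem A, a filling $W$ is simply connected and has the torsion-free homology of $W_0$. By [Sm], it has a handle decomposition with one $0$-handle, $b_2$ two-handles and $b_3$ three-handles.

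The attaching $2$-spheres are null-homologous, hence null-homotopic. By (∗) they can be isotoped into a ball. So $W=S\natural E$, where $S$ is a boundary sum of $b_2$ disc bundles over $S^2$, and $E$ is a ball with $3$-handles attached.

The manifold $S$ is determined by $b_2$ and by whether $w_2(W)$ vanishes. The latter is detected on $Y$, since restriction is injective in degree two.

As $\pi_2(SO(3))=0$, the handlebody $E$ is determined by its skew-symmetric intersection form [Wa]. Such a form on $\mathbb Z^{b_3}$ is determined by $b_3$ and its cokernel. Here the cokernel is $\ker(H_2(Y)\to H_2(W))$.

By Theorem A, all these data agree for $W$ and $W_0$. ∎

### Proof of Corollary D

By Theorem A, $H^2(W,Y)\cong H_{2n-2}(W)=0$. So restriction to $Y$ is injective in degree two, and $c_1(W)$ is torsion. Zhou's theorem [Z2, Theorem 1.1] states that a Liouville filling with torsion $c_1$ has the integral intersection form of the flexible filling. ∎
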